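\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\Exp}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Jc}{J_{\rm c}}
\newcommand{\rc}{{\rm c}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vno}{\varnothing}
\newcommand{\bD}{\bar D}
\newcommand{\cn}{\leftrightarrow}
\newcommand{\ncn}{\nleftrightarrow}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Step}[1]{\par\medskip\noindent\emph{#1}\ }

\title{The 1-arm exponent and the scaling laws for the Ising ferromagnet in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

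\begin{document}
\maketitle

\begin{abstract}
Scaling theory predicts that two exponents, the 1-arm exponent $\rho$ and the correlation-length exponent $\nu$, govern the Ising model near its critical point. We consider the nearest-neighbor model on $\Z^3$ and assume that the anomalous dimension $\eta$ exists. We prove that the exponents of the spontaneous magnetization, the susceptibility and the mixing rate, defined as lower limits, satisfy $\beta=\rho\nu$, $\gamma=(2-\eta)\nu$ and $\iota=3-1/\nu$. Widom's law $\gamma=\beta(\delta-1)$ follows. If one of $\beta,\gamma,\nu,\iota$ is a true limit, then all of them are, and the specific-heat exponent exists and equals $\max\{2-3\nu,0\}$.
\end{abstract}

\section{Introduction}
Surround a box of radius $r$ by plus spins. At the critical point, the magnetization at its center is expected to decay as $r^{-\rho}$. Handa, Heydenreich and Sakai \cite{hhs} studied this 1-arm exponent for $d>4$ and gave the mean-field bound $\rho\le1$. Van Engelenburg, Garban, Panis and Severo \cite{egps} proved $\rho=1$ for $d\ge4$. For $d=3$, Pei \cite{p26} obtained polynomial decay, and Li, Mei and Xia \cite{lmx} showed that $\rho=(1+\eta)/2=3/(\delta+1)$ whenever $\eta$ exists. Here $\delta$ is the exponent of the critical isotherm.

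These results concern the critical temperature itself. A main reason for studying $\rho$ is that it should also describe the phase transition. Slightly below the critical temperature, the system should look critical up to some length and ordered beyond it. That length should be the correlation length at the same distance \emph{above} the critical temperature. The spontaneous magnetization would then be the critical 1-spin expectation at that length, that is, $\beta=\rho\nu$.

In this paper we prove this relation for $d=3$, together with the scaling laws of Fisher, Widom and Josephson. The proof rests on correlation inequalities that we derive from the random-current representation and from an inequality of Ding, Song and Sun \cite{dss}.

\subsection{The model}
Let $|x|$ be the maximum norm on $\Z^3$, and let $\Lambda_r=\{|x|\le r\}$ and $\partial\Lambda_r=\{|x|=r\}$. Radii are always rounded down to integers. For a finite set $A$, in particular for a nearest-neighbor bond, we write $\sigma_A=\prod_{x\in A}\sigma_x$. Let $\Exp{\cdot}_r$ be the expectation on $\{\pm1\}^{\Lambda_r}$ with weight $\exp(J\sum_{b\subset\Lambda_r}\sigma_b)$, where $J$ is the inverse temperature. Let $\Exp{\cdot}_r^\zeta$ be the same expectation conditioned on $\sigma=\zeta$ on $\partial\Lambda_r$, and let $\Exp{\cdot}=\lim_{r\uparrow\infty}\Exp{\cdot}_r$. A semicolon denotes a covariance.

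With $o$ the origin and $e=\{o,(0,0,1)\}$, we define
\begin{align}
\pi(r)=\Exp{\sigma_o}_r^+,\qquad E(r)=\Exp{\sigma_e}_r^+-\Exp{\sigma_e}_r,\qquad
G(x)=\Exp{\sigma_o\sigma_x},\qquad g(n)=G(n,0,0).
\end{align}
The spontaneous magnetization, the susceptibility, the correlation length and the specific heat are
\begin{align}
m^*=\lim_{r\uparrow\infty}\pi(r),\qquad \chi=\sum_xG(x),\qquad
\frac1\xi=-\lim_{n\uparrow\infty}\frac{\log g(n)}n,\qquad c_v=\sum_b\Exp{\sigma_e;\sigma_b}.
\end{align}
A subscript c refers to the critical point $\Jc=\inf\{J:m^*(J)>0\}$. Our standing assumption is that $\eta$ exists:
\begin{align}\label{eta}
G_\rc(x)=|x|^{-1-\eta+o(1)}\quad\text{as }|x|\uparrow\infty.
\end{align}

We use three recent results on the critical model:
\begin{gather}
\sum_{x\in\Lambda_r}G_\rc(x)^2\le Cr^3g_\rc(r)^2,\label{bubble}\\
c\sqrt{g_\rc(r)}\le\pi_\rc(r)\le C\sqrt{g_\rc(r)},\label{arm}\\
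\Exp{F}^+_{4r+1,\rc}\le C\Exp{F}_\rc\quad\text{for every $F\ge0$ that depends on the spins in $\Lambda_r$}.\label{plus}
\end{gather}
The bubble bound \eqref{bubble} is due to Huang and to Chang, Liu, Ma and Xu. We take it from \cite[Proposition~1.3]{lmx}, where the references are given, and a reader may also treat it as a second hypothesis. It is immediate if $G_\rc(x)$ is comparable to $|x|^{-1-\eta}$ with $\eta<1/2$. The bounds \eqref{arm} and \eqref{plus} are deduced from it in \cite[Propositions~1.3 and~3.1]{lmx}.

By \eqref{eta} and \eqref{arm}, we have $\pi_\rc(r)=r^{-\rho+o(1)}$ with $\rho=(1+\eta)/2$. The infrared bound and \eqref{bubble} give
\begin{align}\label{range}
1/2\le\rho\le3/4.
\end{align}

\subsection{The main result}
Since the other exponents are not known to exist, we define them as lower limits:
\begin{equation}\label{defs}
\begin{aligned}
\beta&=\liminf_{t\downarrow0}\frac{\log m^*(\Jc+t)}{\log t},&\qquad
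\gamma&=\liminf_{t\downarrow0}\frac{\log\chi(\Jc-t)}{\log(1/t)},\\
\nu&=\liminf_{t\downarrow0}\frac{\log\xi(\Jc-t)}{\log(1/t)},&
\iota&=\liminf_{r\uparrow\infty}\frac{\log E_\rc(r)}{\log(1/r)}.
\end{aligned}
\end{equation}
The last one is the mixing-rate exponent of Duminil-Copin and Manolescu \cite{dm}.

\begin{thm}\label{thm:main}
For the nearest-neighbor Ising model on $\Z^3$, assume \eqref{eta}. Then $0<\nu<\infty$ and
\begin{align}\label{main}
\beta=\rho\nu,\qquad\gamma=(2-\eta)\nu,\qquad\iota=3-\frac1\nu.
\end{align}
If one of the four lower limits in \eqref{defs} is a limit, then all four are, and
\begin{align}\label{alpha}
c_v(\Jc-t)=t^{-\alpha+o(1)}\quad\text{with}\quad\alpha=\max\{2-3\nu,0\}.
\end{align}
\end{thm}

Since $2-\eta=3-2\rho$, and $\delta=(3-\rho)/\rho$ by \cite[Corollary~1.2]{lmx}, the theorem implies
\begin{align}
\gamma=\beta(\delta-1),\qquad 2\beta+\gamma=3\nu.
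\end{align}
When $\alpha>0$, as is expected, we also obtain Rushbrooke's equality $\alpha+2\beta+\gamma=2$.

Several one-sided versions of these laws are classical, such as Fisher's inequality $\gamma\le(2-\eta)\nu$; see \cite{f69,s81}. Scaling laws with equality were proven by Kesten \cite{k87} for planar percolation and in \cite{dm} for planar random-cluster models. For the Ising model with $d\ge4$, the exponents take their mean-field values \cite{af,dp}. For $d=3$, the equalities in \cite{lmx} involve only $\eta$, $\rho$ and $\delta$, and we know of no earlier equality involving $\alpha$, $\beta$, $\gamma$ or $\nu$. The relation between $\iota$ and $\nu$ for $d>2$ appears in \cite{egps} as an extrapolation from \cite{dm}.

\subsection{Derivation of the scaling laws in outline}
In the plane, the argument of \cite{k87,dm} runs as follows. Changing $J$ by $t$ has an effect of order $t\,r^2E_\rc(r)$ at scale $r$. While this is small, the model looks critical. Once it is large, the model is ordered or disordered, according to the sign of the change. Both statements are proven by gluing planar crossings, which is not possible on $\Z^3$.

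We keep the plan and replace the tools. Let
\begin{align}\label{D}
D(r)=r^3E_\rc(r),\qquad \bD(r)=\max_{1\le s\le r}D(s)\Big(\frac rs\Big)^\kappa,\qquad
L(t)=\min\{r:t\bD(r)\ge1\},
\end{align}
where $\kappa=3/2-\rho$. There are three steps.
\begin{enumerate}[(i)]
\item For $|J-\Jc|\le t$, the model looks critical below $L(t)$. The regularization $\bD$ absorbs the second-order effects of the change.
\item The effect of a plus boundary on the energy can be reproduced by a weak magnetic field. Hence the 2-spin expectation at scale $r$ really does respond to $J$ at rate $D(r)$.
\item This response propagates to larger scales and grows, unless the gradient of $G$ decays quickly. It cannot grow for most values of $J$. So the gradient decays quickly, which forces long-range order for $J>\Jc$ and exponential decay for $J<\Jc$.
\end{enumerate}

\subsection{Further discussion}
\begin{enumerate}
\item\emph{What is not proven.} We do not prove that $\eta$ exists, and our estimates lose subpolynomial factors. We do not treat the correlation length, the susceptibility or the surface tension in the ordered phase.
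\item\emph{Origins of the tools.} The proof of Proposition~\ref{prp:cap} uses two ideas from \cite{lmx}: cancel the bias on a separating layer by a field, and change the couplings while the spin means are held fixed. According to \cite{lmx}, compensating fields also appear in the work of Chang, Liu, Ma and Xu, and capacity estimates for random currents in that of Huang. Inequality \eqref{leb} is a summed form of an inequality of Lebowitz \cite{l77}. Lemma~\ref{lmm:refl} is an inequality of the type found by Hegerfeldt \cite{h77}.
\end{enumerate}

Sections~\ref{ss:rc}--\ref{ss:bc} develop the tools. Steps (i)--(iii) are carried out in Sections~\ref{ss:stab}--\ref{ss:beyond}, and the theorem is deduced in Section~\ref{ss:proof}.

\section{Proof of the results}
\subsection{The random-current representation}\label{ss:rc}
By a ferromagnet we mean an Ising model on a finite graph with couplings $J_b\ge0$. The field is zero unless it is indicated by a subscript. A nonnegative field may be viewed as a set of couplings to a ghost site $\fg$. A superscript $/B$ means that the set $B$ is contracted to one vertex, whose spin we denote by $\tau_B$. We use the following known facts.
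\begin{enumerate}[(a)]
\item The Griffiths and Ginibre inequalities \cite{g70}: $\Exp{\sigma_A}$ is nonnegative and nondecreasing in the couplings, and $\Exp{\sigma_A}_{h'}\le\Exp{\sigma_A}_h$ if $|h'|\le h$. We also use the FKG lattice condition, and the Gaussian inequality \cite{n75}, which bounds an even correlation by the sum over pairings of products of 2-spin expectations.
\item The GHS inequality \cite{ghs}: $\Exp{\sigma_x;\sigma_y}_h$ is nonincreasing in $h\ge0$. In particular,
\begin{gather}
\sum_yh_y\Exp{\sigma_x;\sigma_y}_h\le\Exp{\sigma_x}_h\le\sum_yh_y\Exp{\sigma_x\sigma_y},\label{ghs1}\\
\Exp{\sigma_x\sigma_y}^{/B}\le\Exp{\sigma_x\sigma_y}+\Exp{\sigma_x\tau_B}^{/B}\Exp{\sigma_y\tau_B}^{/B}.\label{ghs2}
\end{gather}
On the lattice, \eqref{ghs2} gives
\begin{align}\label{free}
\Exp{\sigma_x\sigma_y}_r\ge G(x-y)-\pi(r/2)^2\qquad[x,y\in\Lambda_{r/2}].
\end{align}
\item The Ding--Song--Sun inequality \cite[Theorem~1.1 and Corollary~1.3]{dss}: for $h\ge0$ and an arbitrary real field $f$,
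\begin{align}\label{dss}
\Exp{\sigma_x}_{f+h}-\Exp{\sigma_x}_{f-h}\le2\Exp{\sigma_x}_h,\qquad
\Exp{\sigma_x;\sigma_y}_f\le\Exp{\sigma_x\sigma_y}.
\end{align}
\item On $\Z^3$, $G$ is nonincreasing in each $|x_i|$, and $g(\|x\|_1)\le G(x)\le g(|x|)$ \cite{mms}. With \eqref{bubble}, this gives $g_\rc(r)\le Cg_\rc(2r)$. By (a), $g(n)\le e^{-n/\xi}$ and $G(x)\le\pi(|x|/2)^2$.
\item By the spectral representation that follows from reflection positivity (see \cite[Section~5]{ad}), $g(n)$ and $g(n)-G(n,y)$ are nonnegative, nonincreasing and convex in $n\ge0$, for every $y\in\Z^2$. By the infrared bound \cite{fss} and (d), $g(n)\le(m^*)^2+C/n$ for $J\ge\Jc/2$.
\item For small $t>0$, $m^*(\Jc+t)\ge c\sqrt t$ \cite{abf}.
\end{enumerate}

A current $\mathbf n$ assigns a nonnegative integer to each bond. It has weight $w(\mathbf n)=\prod_bJ_b^{n_b}/n_b!$, and $\partial\mathbf n$ is the set of vertices $x$ for which $\sum_{b\ni x}n_b$ is odd. Let $Z=\sum_{\partial\mathbf n=\vno}w(\mathbf n)$ and
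\begin{align}
\W^A[F]=\frac1{Z^2}\sum_{\partial\mathbf n=A,\ \partial\mathbf m=\vno}w(\mathbf n)w(\mathbf m)F(\mathbf n+\mathbf m).
\end{align}
Repeated sources cancel in pairs. Connections $x\cn y$ and clusters $\cC(x)$ refer to the bonds with $n_b+m_b>0$. The source-switching lemma \cite{ghs,a82} states that
\begin{align}\label{switch}
\Exp{\sigma_A\sigma_B}\Exp{\sigma_B}=\W^A[\text{every cluster contains an even number of vertices of }B].
\end{align}

We will often condition on a cluster. If $F$ depends only on the bonds in $U^c$, then
\begin{align}\label{cond}
\W^A[\mathbf 1\{\cC(x)=U\}F]=w_{A\cap U}(U)\Big(\frac{Z_{U^c}}Z\Big)^2\,\W_{U^c}^{A\setminus U}[F].
\end{align}
The subscript $U^c$ refers to the induced graph, and $w_{A\cap U}(U)$ depends only on the couplings inside $U$. By (a), \emph{the ratio $Z_{U^c}/Z$ is nonincreasing in every coupling}.

\subsection{Correlation inequalities}
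In a ferromagnet with a distinguished bond $e=\{u,v\}$, let
\begin{align}
\cE(x,y)=\Exp{\sigma_e;\sigma_x\sigma_y}=\W^{uvxy}[x\ncn y]\ge0.
\end{align}

\begin{prp}\label{prp:rc}
The following hold in every ferromagnet.
\begin{enumerate}[\rm(i)]
\item For $x,y\notin B$, possibly equal,
\begin{align}\label{hit}
\W^{xy}[x\cn B]\le\Exp{\sigma_x\tau_B}^{/B}\Exp{\sigma_y\tau_B}^{/B}.
\end{align}
\item For a field $h\ge0$ that vanishes on $e$,
\begin{align}\label{field}
\Exp{\sigma_e}_h-\Exp{\sigma_e}\le\frac12\sum_{x,y}h_xh_y\,\cE(x,y).
\end{align}
\item For vertices $y,z$, a set $B$, $\lambda>0$ and an integer $k\ge1$,
\begin{align}\label{leb}
\sum_{x\in B}\Big(\cE(x,z)\Exp{\sigma_x\sigma_y}-\cE(x,y)\Exp{\sigma_x\sigma_z}\Big)
\le\lambda\,\cE(y,z)+\frac{C_k}{\lambda^{2k-1}}\Big(\sum_{x,x'\in B}\Exp{\sigma_x\sigma_{x'}}^2\Big)^k.
\end{align}
\end{enumerate}
\end{prp}

\begin{proof}
(i) Expand $\W^{xy}[x\ncn B]$ by \eqref{cond}. Contracting $B$ leaves the cluster weights unchanged and decreases $Z_{U^c}/Z$. After the contraction, the sum equals $\Exp{\sigma_x\sigma_y}^{/B}-\Exp{\sigma_x\tau_B}^{/B}\Exp{\sigma_y\tau_B}^{/B}$, by \eqref{switch}. Since $\W^{xy}[1]=\Exp{\sigma_x\sigma_y}\le\Exp{\sigma_x\sigma_y}^{/B}$, the claim follows.

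(ii) We have $\Exp{\sigma_e;\sigma_x}_h=\W^{uvx\fg}[x\ncn\fg]$. On this event, $\cC(x)$ contains exactly one of $u,v$. Hence
\[
\Exp{\sigma_e;\sigma_x}_h=\sum_{U\ni x,u;\ U\not\ni v}w_{xu}(U)\Big(\frac{Z_{U^c}(h)}{Z(h)}\Big)^2\Exp{\sigma_v}_{U^c,h}+(\text{the same with $u,v$ exchanged}).
\]
Bound the ratio by its value at $h=0$, and bound $\Exp{\sigma_v}_{U^c,h}$ by $\sum_yh_y\Exp{\sigma_v\sigma_y}_{U^c}$. The result is the corresponding expansion of $\sum_yh_y\cE(x,y)$. Integrating along the segment from $0$ to $h$ gives \eqref{field}.

(iii) Write $\W=\W^{uvyz}$. The terms containing $\Exp{\sigma_e}$ cancel in the summand. By \eqref{switch}, the summand therefore equals
\[
\W[y\cn x]-\W[z\cn x]\le\W[y\cn x,\ y\ncn z].
\]
With $X=|\cC(y)\cap B|$, the sum is at most $\W[X\mathbf 1\{y\ncn z\}]\le\lambda\cE(y,z)+\lambda^{1-2k}\W[X^{2k}]$. By \eqref{switch} again,
\[
\W[X^{2k}]\le\sum_{x_1,\dots,x_{2k}\in B}\Exp{\sigma_e\sigma_y\sigma_z\sigma_{x_1}\cdots\sigma_{x_{2k}}}\Exp{\sigma_{x_1}\cdots\sigma_{x_{2k}}}.
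\]
The right side is the expectation of $\sigma_e\sigma_y\sigma_z(\sum_{x\in B}\sigma_x\sigma'_x)^{2k}$, where $\sigma'$ is an independent copy. Replacing the first three factors by 1 bounds it by $\sum\Exp{\sigma_{x_1}\cdots\sigma_{x_{2k}}}^2$. The Gaussian and Schwarz inequalities now give \eqref{leb} with $C_k=((2k-1)!!)^2$.
\end{proof}

The next inequality resembles the Simon--Lieb inequality, but it involves the capacity of the separating set instead of its size. Let $C_{xy}=\Exp{\sigma_x\sigma_y}$, which is a positive-definite matrix. Define $1/\capa(A)$ as the minimum of $(\varphi,C\varphi)$ over probability vectors $\varphi$ on $A$. Note that $\capa(A)\le1/\min_{a,a'\in A}C_{aa'}$.

\begin{prp}\label{prp:cap}
Let $x,y\notin A$ be distinct vertices of a ferromagnet, and suppose that every path from $x$ to $y$ meets $A$. Let $M_x=\max_{a\in A}C_{xa}$, and define $M_y$ likewise. Then
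\begin{align}\label{cap}
\Exp{\sigma_x\sigma_y}\le2\capa(A)\,M_xM_y.
\end{align}
\end{prp}

\begin{proof}
\emph{Step 1: Deleting bonds at fixed means.}
Fix a vector $m$ and a bond $\{u,v\}$, and let $f=C^{-1}m$. Expanding $\Exp{\sigma_u;\sigma_v}_{\lambda f}\le C_{uv}$ to second order in $\lambda$ gives $(f,\frac{\partial C}{\partial J_{uv}}f)\le2m_um_v$. That is,
\[
\frac{\partial}{\partial J_{uv}}(m,C^{-1}m)\ge-2m_um_v.
\]
Hence deleting bonds with $m_um_v\le0$ does not increase $(m,C^{-1}m)$.

\Step{Step 2: A compensating field.}
We may assume $M_x,M_y>0$, since otherwise $C_{xy}=0$. Let $f=M_y\mathbf 1_x+M_x\mathbf 1_y$. Choose $\varphi\ge0$, supported on $A$, to minimize $q=(f-\varphi,C(f-\varphi))$, and let $m=C(f-\varphi)$. Minimality gives $m\le0$ on $A$ and $(\varphi,m)=0$. Thus $q=(m,C^{-1}m)=(f,m)$.

Delete all bonds between $\{m>0\}$ and $\{m\le0\}$, and let $C'$ be the new correlation matrix. If both $x$ and $y$ lie in $\{m>0\}$, they are now disconnected. So, with $f'=f\mathbf 1_{\{m>0\}}$,
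\[
q=2(f,m)-(m,C^{-1}m)\le2(f',m)-(m,C'^{-1}m)\le(f',C'f')\le M_x^2+M_y^2.
\]
On the other hand, $Cf\le2M_xM_y$ on $A$. Writing $p=\sum_a\varphi_a$, we get
\[
q\ge(f,Cf)-4pM_xM_y+\frac{p^2}{\capa(A)}\ge M_x^2+M_y^2+2M_xM_yC_{xy}-4\capa(A)M_x^2M_y^2.
\]
Comparing the two bounds proves \eqref{cap}.
\end{proof}

From now on $e$ is the lattice bond $\{o,(0,0,1)\}$. It is fixed by the reflection $\bar x=(-x_1,x_2,x_3)$.

\begin{lmm}\label{lmm:refl}
On $\Z^3$, if $x_1,y_1>0$, then $\cE(x,y)\le\cE(x,\bar y)$.
\end{lmm}

\begin{proof}
It suffices to work in $\Lambda_r$. For $z_1\ge0$, let $p_z=(\sigma_z+\sigma_{\bar z})/2$ and $q_z=(\sigma_z-\sigma_{\bar z})/2$. Given $A=\{q=0\}$, the fields $p$ on $A$ and $q$ on its complement are independent ferromagnets. The law of $A$ is proportional to the product of their partition functions, and each factor is log-supermodular in $A$ by (a). The conditional mean of $\sigma_e=p_up_v$ increases with $A$, and that of $q_xq_y$ decreases. By the FKG inequality, $\cE(x,y)-\cE(x,\bar y)=2\Exp{\sigma_e;q_xq_y}\le0$.
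\end{proof}

\subsection{The influence of boundary conditions}\label{ss:bc}
We now allow the lattice couplings to depend on the bond. For $0\le s<r$, take $\Lambda_r$ and contract $\Lambda_s$ to a vertex $S$ and $\partial\Lambda_r$ to a vertex $T$. Define
\begin{align}
\theta(s,r)=\Exp{\sigma_S\sigma_T},\qquad \Omega(r)=\max_\zeta\Exp{\sigma_e}_r^\zeta-\min_\zeta\Exp{\sigma_e}_r^\zeta.
\end{align}
We set $\theta(s,r)=1$ for $s\ge r$ and $\Omega(r)=2$ for $r<2$, so that the estimates below also cover bounded radii. We have $\theta(0,r)=\pi(r)$ and $E\le\Omega$, and $\theta,E,\Omega$ are nonincreasing in $r$.

For any field, let $p_{\pm\pm}$ be the joint law of $(\sigma_S,\sigma_T)$, and let $e^{\cT}=p_{++}p_{--}/(p_{+-}p_{-+})$. In zero field, $e^{\cT}=(\frac{1+\theta}{1-\theta})^2$.

\begin{lmm}\label{lmm:mix}
Let $F$ be a function of the spins in $\Lambda_s$, and let $\theta=\theta(s,r)$.
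\begin{enumerate}[\rm(i)]
\item In any field, if $F\ge0$, then $\Exp F_r^\zeta\le e^{2\cT}\Exp F_r^{\zeta'}$ for all $\zeta,\zeta'$. In zero field, $e^{2\cT}\le3$ if $\theta\le1/10$.
\item If $s\ge1$, $\theta\le1/10$ and $\mu$ is a mixture of the measures $\Exp\cdot_r^\zeta$, then $\Omega(r)\le3(\Exp{\sigma_e}_s^+-\mu(\sigma_e))$. In particular, $\Omega(r)\le3E(s)$.
\item If $F$ is even, then $|\Exp F_r^+-\Exp F_r|\le2\theta^2\|F\|_\infty$.
\item Suppose that a ferromagnet coincides with the lattice in $B=\Lambda_s$, $s\ge1$. Then, for $x,y\notin B$,
\begin{align}\label{three}
\cE(x,y)\le\Omega(s)\,\Exp{\sigma_x\tau_B}^{/B}\Exp{\sigma_y\tau_B}^{/B}.
\end{align}
With $2$ in place of $\Omega(s)$, this holds for all $x,y$.
\end{enumerate}
\end{lmm}

\begin{proof}
(i) Let $Z(\omega,\zeta)$ be the partition function of the shell with inner boundary condition $\omega$ and outer boundary condition $\zeta$. It is log-supermodular. Therefore $Z(\omega,\zeta)Z(-,-)/(Z(\omega,-)Z(-,\zeta))$ is increasing in both arguments and lies in $[1,e^\cT]$. The claim follows.

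(ii) Apply (i) to $F(\omega)=\Exp{\sigma_e}_s^+-\Exp{\sigma_e}_s^\omega$, which is nonnegative by (a). For the second claim, take $\mu=\Exp\cdot_r$.

(iii) Integrating the first inequality in \eqref{dss} from $0$ to $h$ gives
\[
Z(f+h)Z(f-h)Z(0)^2\le Z(f)^2Z(h)^2.
\]
Let $f\uparrow\infty$ on $\Lambda_s$ and $h\uparrow\infty$ on $\partial\Lambda_r$. We obtain $q_+q_-\le q_S^2q_T^2$. Here $q_S$ and $q_T$ are the probabilities under $\Exp\cdot_r$ that $\Lambda_s$, respectively $\partial\Lambda_r$, is all plus, and $q_\pm$ is the probability that $\Lambda_s$ is all plus and $\partial\Lambda_r$ is all $\pm$.

Let $I$ be the indicator that the spins on $\partial\Lambda_r$ are all equal, so that $\Exp F_r^+=\Exp{FI}_r/\Exp I_r$. It is a nonnegative combination of spin products. By (a), the density of the conditioned law of the spins in $\Lambda_s$ satisfies
\[
\frac{\Exp{I\mid\omega}_r}{\Exp I_r}\le\frac{q_++q_-}{2q_Sq_T}\le\frac{q_++q_-}{2\sqrt{q_+q_-}}=\frac1{\sqrt{1-\theta^2}}.
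\]
The total variation distance is thus at most $1-\sqrt{1-\theta^2}\le\theta^2$.

(iv) Let $Y$ be the conditional mean of $\sigma_x\sigma_y$ given the spins in $B$. By (a) and \eqref{ghs2}, $Y-\Exp Y\le\Exp{\sigma_x\tau_B}^{/B}\Exp{\sigma_y\tau_B}^{/B}$. Moreover, $\cE(x,y)=\Exp{X(Y-\Exp Y)}$ with $X(\omega)=\Exp{\sigma_e}_s^\omega-\min_\zeta\Exp{\sigma_e}_s^\zeta\in[0,\Omega(s)]$. For the last claim, use $X=1+\sigma_e$.
\end{proof}

From here on, $N$ is a large parameter. We write $A\lesssim B$ if $A\le N^{o(1)}B$ as $N\uparrow\infty$, uniformly in the scales, points and couplings under consideration.

\begin{prp}\label{prp:theta}
For $0\le s<r\le N$, we have $\theta_\rc(s,r)\lesssim((s+1)/r)^\rho$.
\end{prp}

\begin{proof}
We omit the subscript c and may assume $s\ge1$. Fix $\vep>0$, and let $b=\lceil N^\vep\rceil$ and $\ell_i=sb^i$ for $1\le i\le k$. The constant $k$ will not depend on $\vep$. It suffices to prove $\theta(s,r)\lesssim b^{k+1}(s/r)^\rho$, so we may assume $r\ge b\ell_k$.

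\Step{Step 1: Finding a layer with a small bias.}
Let $\varpi(x)$ be the infinite-volume mean of $\sigma_x$ given that $\Lambda_s$ is all plus, and let $x_i$ maximize $\varpi$ on $\partial\Lambda_{\ell_i}$. Let $Y_i$ be the conditional mean of $\sigma_{x_i}/\sqrt{g(\ell_i)}$ given the spins at distance at least $\ell_i/2$ from $x_i$. By \eqref{arm}, $|Y_i|\le C$. For $i<j$, by \eqref{eta},
\[
\Exp{Y_iY_j}=\frac{G(x_i-x_j)}{\sqrt{g(\ell_i)g(\ell_j)}}\le C\sqrt{g(\ell_j)/g(\ell_i)}=o(1).
\]
Hence $\Exp{(\sum_iY_i)^2}\le Ck$. By \eqref{plus}, the FKG inequality and Bayes' formula, conditioning $\Lambda_s$ to be all plus multiplies the law of the spins outside $\Lambda_{4s}$ by a density at most $C$. Therefore $\sum_i\varpi(x_i)/\sqrt{g(\ell_i)}\le C\sqrt k$. For some $\ell=\ell_i$, we thus have
\[
\varpi_*:=\max_{\partial\Lambda_\ell}\varpi\le C\sqrt{g(\ell)/k}.
\]

\Step{Step 2: A continuity argument.}
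In $\Lambda_r$, contract $\Lambda_s$ to $S$, and join a new vertex $T$ to each vertex of $\partial\Lambda_r$ with coupling $\lambda$. Then $\theta_\lambda=\Exp{\sigma_S\sigma_T}$ is continuous in $\lambda$, vanishes at $\lambda=0$, and tends to $\theta(s,r)$ as $\lambda\uparrow\infty$.

Let $A=\partial\Lambda_\ell$ and $p=\pi(r/2)$, so that $p=o(\sqrt{g(\ell)})$. By \eqref{free}, $\capa(A)\le\Gamma:=C/g(\ell)$. The GHS inequality, with $T$ or $S$ fixed to be plus, gives
\[
M_S\le\varpi_*+\theta_\lambda M_T,\qquad M_T\le p+\theta_\lambda M_S.
\]
Let $q=2(\varpi_*+p)$, and choose $k$ so that $2\Gamma q^2\le1/4$ for large $N$. If $\theta_\lambda\le1/2$, then $M_S,M_T\le q$, and \eqref{cap} gives $\theta_\lambda\le1/4$. By continuity, $\theta_\lambda\le1/4$ for all $\lambda$. Using \eqref{cap} again,
\[
\theta_\lambda\le2\Gamma q(p+\theta_\lambda q)\le\sqrt\Gamma\,p+\theta_\lambda/4.
\]
Thus $\theta(s,r)\le Cp/\sqrt{g(\ell)}\lesssim(\ell/r)^\rho\le b^k(s/r)^\rho$.
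\end{proof}

\subsection{Stability below the characteristic length}\label{ss:stab}
By \eqref{D}, $\bD(r)/r^\kappa$ is nondecreasing and $cr^\kappa\le\bD(r)\le r^3$. We call a sequence of scales $N\uparrow\infty$ \emph{good} if $D(N)\gtrsim\bD(N)$ along it.

\begin{prp}\label{prp:stab}
Fix $\vep>0$ and let $t=N^{-\vep}/\bD(N)$. Uniformly in couplings with $|J_b-\Jc|\le t$, in $0\le s<r\le N$ and in $1\le|x|\le N$,
\begin{align}\label{stab}
\theta(s,r)\lesssim\Big(\frac{s+1}r\Big)^\rho,\qquad \Omega(r)\lesssim\frac{\bD(r)}{r^3},\qquad G(x)\gtrsim|x|^{-2\rho}.
\end{align}
Along a good sequence, we also have $E(N/4)\gtrsim\bD(N)/N^3$.
\end{prp}

\begin{proof}
The set of allowed couplings is convex and invariant under lattice symmetries. So a uniform bound applies around every bond and along every interpolation below.

Let $a=\vep/10$. We prove the first two bounds for $r\le\min\{N^{ja},N\}$ by induction on $j$. The case $j=0$ is trivial, and the number of steps is bounded. By monotonicity in $r$, the bounds on one range hold on the next with the extra factors $N^a$ and $N^{3a}$, respectively. Steps 1 and 2 remove these factors.

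\Step{Step 1: The bound on $\theta$.}
We may assume $5s+5<r/4$. Move the couplings in the shell $\{5s+5\le|x|\le r/4\}$ linearly to $\Jc$. Afterwards, $\theta(s,r)$ is at most $\theta_\rc(5s+5,r/4)$, to which Proposition~\ref{prp:theta} applies. For a bond at distance $\ell$ from $o$, use \eqref{three} with a box of radius $\ell/4$ around that bond. The total change of $\theta(s,r)$ is at most
\[
Ct\sum_{5s+5\le\ell\le r/4}\ell^2\,\Omega(\ell/4)\,\theta(s,\ell/2)\,\theta(2\ell,r)
\lesssim N^{5a}\,t\bD(r)\Big(\frac{s+1}r\Big)^\rho.
\]
Since $N^{5a}t\bD(r)\le1$, the first bound follows. In particular, there is $K=N^{o(1)}$ such that $\theta(s,Ks)\le1/10$ on the current range.

\Step{Step 2: The bound on $\Omega$.}
Let $b$ be a bond at distance $\ell\le r/4$ from $o$. Then
\[
\frac{\partial E(r)}{\partial J_b}=\Exp{\sigma_e;\sigma_b}_r^+-\Exp{\sigma_e;\sigma_b}_r.
\]
If $\ell\ge8$, replace $\sigma_e$ and $\sigma_b$ by their conditional means in the boxes of radius $\ell/4$ around them, and subtract constants. This changes neither covariance, and it produces even functions bounded by $\Omega(\ell/4)$. By Lemma~\ref{lmm:mix}(iii), the derivative is at most $C\Omega(\ell/4)^2\theta(2\ell+1,r)^2$ in absolute value. This also holds for $\ell<8$. So any allowed change of the couplings in $\Lambda_{r/4}$ changes $E(r)$ by at most
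\begin{align}\label{err}
N^{8a+o(1)}\,t\sum_{1\le\ell\le r}\frac{\bD(\ell)^2}{\ell^4}\Big(\frac\ell r\Big)^{2\rho}
\lesssim N^{8a}\,t\,\frac{\bD(r)^2}{r^3}\le N^{-\vep/5}\frac{\bD(r)}{r^3}.
\end{align}
We have used $\bD(\ell)\le\bD(r)(\ell/r)^\kappa$ and $2\kappa+2\rho=3$, which is the reason for the choice of $\kappa$.

When the couplings in $\Lambda_{r/4}$ are critical, $E(r)\le E_\rc(r/4)$. Hence $E(r)\lesssim\bD(r)/r^3$ for all allowed couplings. By Lemma~\ref{lmm:mix}(ii), $\Omega(r)\le3E(r/K)\lesssim\bD(r)/r^3$ for $r\ge K$, and the bound is trivial for $r<K$. This completes the induction.

For the lower bound on $E$, start from critical couplings and change those in $\Lambda_{N/4}$ to the given ones. By \eqref{err}, $E(N/4)\ge E_\rc(N)-N^{-\vep/5+o(1)}\bD(N)/N^3$. This proves the last claim.

\Step{Step 3: The bound on $G$.}
Let $r=|x|$, and work in an arbitrarily large free box. If the couplings in $\Lambda_{Kr}$ are critical and $K=N^{o(1)}$ is large enough, then $G(x)\gtrsim r^{-2\rho}$ by \eqref{free}. Now restore these couplings, using \eqref{three}. A bond at distance $\ell\le r/8$ from $o$ or $x$ contributes to the derivative at most
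\[
\Omega(\ell/4)\,\pi(\ell/2)\,\theta(2\ell+1,r/2)\,\pi(r/2)\lesssim\bD(r)(\ell+1)^{-3}r^{-2\rho}.
\]
Any other bond contributes at most $\Omega(r/16)\pi(r/16)^2\lesssim\bD(r)r^{-3-2\rho}$. The total change is $\lesssim t\bD(r)r^{-2\rho}\le N^{-\vep}r^{-2\rho}$.
\end{proof}

In this setting, (d) also gives $G(x)\lesssim|x|^{-2\rho}$ for $1\le|x|\le2N$. Below, $K=N^{o(1)}$ is an integer that tends to infinity and exceeds a large fixed power of the factors hidden in \eqref{stab}. In particular, $\theta(s,Ks)\le1/10$ whenever $s\ge1$ and $Ks\le N$.

\subsection{The response of the 2-spin expectation}
We return to homogeneous couplings, and $\cE$ now refers to the infinite-volume state.

\begin{prp}\label{prp:resp}
Fix $\vep\in(0,1)$, and let $Q=\{x\in\Lambda_N:|x_1|\ge N^{1-\vep}\}$. Along a good sequence, uniformly in $|J-\Jc|\le N^{-\vep}/\bD(N)$,
\begin{align}\label{resp}
\sum_{x,y\in Q}\cE(x,y)\gtrsim\bD(N)N^{3-2\rho}.
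\end{align}
\end{prp}

\begin{proof}
Fix $a\in(0,\vep/6)$ and let $\ell=N^{1-a}$. There are four steps.

\Step{Step 1: Nearby spins have nearly equal means.}
We claim that, for $1\le|z|\le n\le N^{1-a/2}$,
\begin{align}\label{equi}
\max_\zeta\big|\Exp{\sigma_o-\sigma_z}_{3K^2n}^\zeta\big|\lesssim(|z|/n)^{1/2}n^{-\rho}.
\end{align}
Let $Y_x=\sigma_x-\sigma_{x+z}$ for $x\in\Lambda_n$. Since $G$ is unimodal along each coordinate line, telescoping gives
\[
\sum_{y\in\Lambda_n}|\Exp{Y_xY_y}|\le C|z|\sum_{y\in\Lambda_{3n}:\,y_1=0}G(y)\lesssim|z|n^{2-2\rho}.
\]
This bounds the norm of the matrix $\Exp{Y_xY_y}$. Fix $\zeta$ and let $c_x=\Exp{Y_x}^\zeta_{2Kn}$. By Lemma~\ref{lmm:mix}(i),
\[
\sum_xc_x^2=\Big\langle\sum_xc_xY_x\Big\rangle_{2Kn}^\zeta\le3\Big\langle\Big|\sum_xc_xY_x\Big|\Big\rangle
\lesssim\Big(|z|n^{2-2\rho}\sum_xc_x^2\Big)^{1/2}.
\]
Thus $\sum_xc_x^2\lesssim|z|n^{2-2\rho}$. Average over $\zeta$ in the infinite-volume state. For some $x$, the mean of $c_x^2$ is then $\lesssim|z|n^{-1-2\rho}$. By translation invariance and Jensen's inequality, the same bound holds for the mean square of $\Exp{Y_o}_{3Kn}^\zeta$. Another use of Lemma~\ref{lmm:mix}(i) gives \eqref{equi}.

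\Step{Step 2: Replacing a contracted box by single spins.}
Consider any ferromagnet that coincides with the lattice in $\Lambda_{\ell'}$, where $\ell'=\ell N^{o(1)}$ is chosen below, and let $S$ be a vertex outside this box. Let $v(n)=\Exp{\sigma_S\tau_{\Lambda_n}}^{/\Lambda_n}$ and $\Sigma=\sum_{x\in\Lambda_{\ell'}}\Exp{\sigma_S\sigma_x}$. We claim that
\begin{align}\label{local}
v(\ell)\lesssim N^{a/4}\ell^{\rho-3}\,\Sigma+N^{-10}.
\end{align}

Let $n=\ell N^{o(1)}$. Contract $B=\Lambda_n$, and apply \eqref{cap} to $S$ and $B$ with $A=\partial\Lambda_{Kn}$. By \eqref{free} in $\Lambda_{K^2n}$, we have $\capa(A)\lesssim(Kn)^{2\rho}$. Also,
\[
M_B\le\theta(n,Kn/2)\,\pi(Kn/2)\lesssim K^{-\rho}(Kn)^{-\rho}.
\]
The factors hidden in these two bounds do not involve $K$, so $2\capa(A)M_B^2\le1/2$ by the choice of $K$. By \eqref{ghs2}, $M_S\le\max_{x\in A}\Exp{\sigma_S\sigma_x}+v(n)M_B$. The second term can be absorbed into the left side of \eqref{cap}, and we obtain
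\[
v(n)\lesssim\ell^\rho\max_{x\in A}\Exp{\sigma_S\sigma_x}.
\]

Next, condition on the spins on $\partial\Lambda_{4K^3n}$. The conditional mean of $\sigma_S$ is at most $v(4K^3n)$ in absolute value. So \eqref{equi} gives, for $x\in A$ and $|z|\le\ell N^{-a/12}$,
\[
|\Exp{\sigma_S\sigma_x}-\Exp{\sigma_S\sigma_{x+z}}|\lesssim N^{-a/24}\ell^{-\rho}\,v(4K^3n).
\]
Averaging over $z$, we arrive at
\[
v(n)\lesssim N^{a/4}\ell^{\rho-3}\,\Sigma+N^{-a/24}\,v(4K^3n).
\]
Iterate this $k=\lceil240/a\rceil$ times from $n=\ell$, and use $v\le1$. This proves \eqref{local} with $\ell'=(4K^3)^{k+1}\ell$.

\Step{Step 3: A weak field screens the boundary.}
Let $r=N/(4K)$, $R=r/(3K)$ and $s=R/K$. In $\Lambda_r$, contract $\Lambda_s$ to $S$ and $\partial\Lambda_r$ to $T$. Put a constant field $h\le\ell^{\rho-3}$ on the shell $H=\{R\le|x|\le3R\}$.

Cover $\partial\Lambda_{2R}$ by boxes $B_z=z+\Lambda_\ell$ whose centers lie on it and are $\ell$-separated. Let $B'_z=z+\Lambda_{\ell'}$ and $B''_z=z+\Lambda_{K\ell'}$. These boxes lie in $H$, and each point belongs to $N^{o(1)}$ of them. For $x\in B''_z$, the GHS inequality gives
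\[
\Exp{\sigma_x}_h\le\pi(\ell)+h\sum_{y\in\Lambda_\ell}G(y)\lesssim\ell^{-\rho}.
\]
We can therefore choose $h=\ell^{\rho-3}N^{-o(1)}$ so that $\sum_{x\in B''_z}h\Exp{\sigma_x}_h\le1$ for every $z$. We claim that
\begin{align}\label{screen}
\Exp{\sigma_S;\sigma_T}_h\lesssim N^{-a/4}.
\end{align}

By \eqref{switch}, the left side is $\W^{ST}[S\ncn\fg]$. It is at most $\sum_zq_z$, where
\[
q_z=\W^{ST}[S\ncn\fg,\ S\cn B_z].
\]
First condition on $\cC(S)$. By \eqref{cond}, its complement carries two independent sourceless currents. Removing the field from $B''_z$ lowers the logarithm of their partition function by at most 1. So, with probability at least $e^{-2}$, neither current uses a ghost bond at $B''_z$. Given this, \eqref{hit} with $x=y=\fg$ bounds the probability of $\fg\cn B'_z$ by $\theta(\ell',K\ell')^2\le1/100$. Therefore
\[
q_z\le8\,\W^{ST}[S\ncn\fg,\ S\cn B_z,\ \fg\ncn B'_z].
\]

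Now condition on $\cC(\fg)$ instead. Its complement is a zero-field ferromagnet that contains $B'_z$. Apply \eqref{hit} there. The factor involving $T$ is at most $\theta(\ell,R)\lesssim N^{-a/2}$, and we bound the factor involving $S$ by \eqref{local}. By \eqref{cond} and \eqref{switch},
\[
\W^\vno\big[\mathbf 1\{S,x\notin\cC(\fg)\}\Exp{\sigma_S\sigma_x}_{\cC(\fg)^c}\big]=\Exp{\sigma_S;\sigma_x}_h.
\]
Since there are at most $CN^2$ boxes and $\ell^{\rho-3}\lesssim h$, we obtain
\[
\sum_zq_z\lesssim N^{-a/4}\sum_{x\in H}h\Exp{\sigma_S;\sigma_x}_h+N^{-8}.
\]
The last sum is at most 1, by \eqref{ghs1}. This proves \eqref{screen}.

\Step{Step 4: Conclusion.}
The means of $\sigma_S$ and $\sigma_T$ lie in $[0,1/10]$, since they are at most $\theta(s,R)$ and $\theta(3R,r)$. Moreover,
\[
4p_{ij}=(1+i\Exp{\sigma_S}_h)(1+j\Exp{\sigma_T}_h)+ij\Exp{\sigma_S;\sigma_T}_h\qquad[i,j=\pm1].
\]
Hence \eqref{screen} implies $\cT\lesssim N^{-a/4}$. There is no field in $\Lambda_s$, so Lemma~\ref{lmm:mix}(i) and \eqref{field} give
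\[
\Exp{\sigma_e}_r^+\le\Exp{\sigma_e}^+_{r,h}\le\Exp{\sigma_e}_h+(e^{2\cT}-1)\Omega(s)
\le\Exp{\sigma_e}+\frac{h^2}2\sum_{x,y\in H}\cE(x,y)+N^{-a/4+o(1)}\frac{\bD(N)}{N^3}.
\]
On the other hand, Lemma~\ref{lmm:mix}(ii) and Proposition~\ref{prp:stab} give
\[
3\big(\Exp{\sigma_e}_r^+-\Exp{\sigma_e}\big)\ge E(N/4)\gtrsim\bD(N)/N^3.
\]
Since $h^{-2}\ge N^{6-2\rho-5a}$, we conclude that $\sum_{x,y\in H}\cE(x,y)\gtrsim\bD(N)N^{3-2\rho-5a}$.

By \eqref{three}, each summand is at most $\Omega(R/2)\pi(R/2)^2\lesssim\bD(N)N^{-3-2\rho}$. At most $CN^{6-\vep}$ pairs have a point outside $Q$, and their contribution is negligible because $5a<\vep$. As $a$ can be arbitrarily small, \eqref{resp} follows.
\end{proof}

\subsection{Beyond the characteristic length}\label{ss:beyond}
Let $\psi(n)=g(n)-g(n+1)$. It is nonnegative and nonincreasing by (e).

\begin{prp}\label{prp:grad}
Fix $\vep\in(0,1)$ and let $t=N^{-\vep}/\bD(N)$. Along a good sequence, each of the intervals $[\Jc-t,\Jc]$ and $[\Jc,\Jc+t]$ contains a value $J$ at which
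\begin{align}\label{grad}
n^3\psi(n)\lesssim N^{2-2\rho+2\vep}\qquad[N\le n\le N^5].
\end{align}
\end{prp}

\begin{proof}
\emph{Step 1: Choosing the temperature.}
Let $\dot G(x)=\sum_b\Exp{\sigma_b;\sigma_o\sigma_x}$. Differentiate $\log(G(x)+N^{-20})$ in finite volume and use Fatou's lemma. This shows that the integral of $\dot G(x)/(G(x)+N^{-20})$ over either interval is at most $C\log N$. So each interval contains a value $J$ with
\begin{align}\label{choice}
\sum_{1\le|x|\le N^6}\frac1{|x|^3}\,\frac{\dot G(x)}{G(x)+N^{-20}}\le\frac{C(\log N)^2}t.
\end{align}
We fix this value.

\Step{Step 2: Reduction to regular scales.}
By monotonicity of $\psi$, it suffices to consider powers of 2. For $N\le n\le2^{20}N$, \eqref{grad} follows from $\psi(n)\le2g(n/2)/n$. For $2^{16}N\le n\le N^5$, we bound $(2n)^3\psi(2n)$ by induction. There is nothing to prove if $\psi(2n)<N^{-20}$, or if $(2n)^3\psi(2n)<(n/4)^3\psi(n/4)$. So we assume
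\begin{align}\label{reg}
\psi(2n)\ge N^{-20},\qquad\psi(2n)\ge2^{-9}\psi(n/4).
\end{align}

Let $n/2\le j\le2n$, and let $z\in\Z^2$ satisfy $\|z\|_1\le2^{-12}n$. The function $\Delta(j)=g(j)-G(j,z)$ is nonnegative and convex by (e), and $\Delta(n/4)\le\|z\|_1\psi(n/4)$ by (d). Hence $\Delta(j)-\Delta(j+1)\le4\Delta(n/4)/n\le\psi(2n)/2$, and so
\begin{align}\label{slope}
G(j,z)-G(j+1,z)\ge\psi(2n)/2.
\end{align}
Let $Y=\{y:n\le y_1\le3n/2,\ |y_2|,|y_3|\le2^{-14}n\}$ and $Q_+=Q\cap\{x_1>0\}$. For $y\in Y$, (d) and \eqref{slope} give
\begin{align}\label{far}
G(x-\bar y)\ge g(2n)\quad[x\in Q],\qquad G(x-y)-G(x-\bar y)\ge N^{1-\vep}\psi(2n)\quad[x\in Q_+].
\end{align}

\Step{Step 3: Moving the first source away.}
Since $\rho\le3/4$, we have $\sum_{x,x'\in\Lambda_N}G(x-x')^2\lesssim N^{6-4\rho}$. In the infinite-volume limit of \eqref{leb}, take $\lambda=N^{3-2\rho+a}$ with $a>0$ arbitrarily small, and then $k$ large. For $B\subset\Lambda_N$, we get
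\begin{align}\label{leb2}
\sum_{x\in B}\Big(\cE(x,z)G(x-y)-\cE(x,y)G(x-z)\Big)\lesssim N^{3-2\rho}\cE(y,z)+N^{-100}.
\end{align}
Use this with $B=Q$ and with $\bar y$ in place of $y$, where $y\in Y$. Sum over $z\in Q$, and note that $\sum_{z\in Q}G(x-z)\lesssim N^{3-2\rho}$. By \eqref{far},
\[
g(2n)\sum_{x,z\in Q}\cE(x,z)\lesssim N^{3-2\rho}\sum_{x\in Q}\cE(x,\bar y)+N^{-96}.
\]
The error term is negligible, by \eqref{resp} and $g(2n)\ge N^{-20}$. For $x\in Q_+$, Lemma~\ref{lmm:refl} gives $\cE(\bar x,\bar y)=\cE(x,y)\le\cE(x,\bar y)$. So $Q_+$ carries at least half of the last sum, and \eqref{resp} yields
\begin{align}\label{one}
\sum_{x\in Q_+}\cE(x,\bar y)\gtrsim\bD(N)\,g(2n)\qquad[y\in Y].
\end{align}

\Step{Step 4: Moving the second source away.}
Use \eqref{leb2} with $B=Q_+$ and with $\bar z$ in place of $z$, and sum over $y,z\in Y$. By Lemma~\ref{lmm:refl}, the sum of the left sides is at least
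\[
\sum_{x\in Q_+}\Big(\sum_{z\in Y}\cE(x,\bar z)\Big)\sum_{y\in Y}\big(G(x-y)-G(x-\bar y)\big).
\]
By \eqref{far} and \eqref{one}, we obtain
\begin{align}\label{two}
|Y|^2\,\bD(N)\,N^{1-\vep}g(2n)\psi(2n)\lesssim N^{3-2\rho}\sum_{y,z\in Y}\cE(y,\bar z).
\end{align}
The error term $|Y|^2N^{-100}$ has been dropped, which is allowed by \eqref{reg}.

Translate each term on the right by $-\bar z$. Different pairs $(y,z)$ give different terms of the sums $\dot G(x)$ with $2n\le|x|\le3n$. For these $x$, we have $G(x)+N^{-20}\le2g(2n)$. By \eqref{choice},
\[
\sum_{y,z\in Y}\cE(y,\bar z)\le\sum_{2n\le|x|\le3n}\dot G(x)\lesssim n^3g(2n)/t.
\]
Since $|Y|\ge cn^3$ and $t\bD(N)=N^{-\vep}$, \eqref{two} becomes $n^3\psi(2n)\lesssim N^{2-2\rho+2\vep}$.
\end{proof}

Define three lengths, each nonincreasing in $t$:
\begin{align}
L_1(t)=m^*(\Jc+t)^{-1/\rho},\qquad L_2(t)=\chi(\Jc-t)^{1/(3-2\rho)},\qquad L_3(t)=\xi(\Jc-t).
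\end{align}

\begin{prp}\label{prp:len}
For $i=1,2,3$, we have $L_i(t)\ge L(t)^{1-o(1)}$ as $t\downarrow0$. Along every good sequence, $L_i(1/\bD(N))\le N^{1+o(1)}$.
\end{prp}

\begin{proof}
\emph{Step 1: The lower bounds.}
For $J<\Jc$, we have $G(x)\le\min\{G_\rc(x),e^{-|x|/\xi}\}$. Hence $L_2\le L_3^{1+o(1)}$. Let $N=\lfloor L(t)^{1-\vep}\rfloor$. Since $\kappa\ge3/4$, we have $t\bD(N)\le N^{-\vep/2}$ for small $t$. By Proposition~\ref{prp:stab},
\[
m^*(\Jc+t)\le\pi(N)\lesssim N^{-\rho},\qquad\chi(\Jc-t)\gtrsim N^{3-2\rho}.
\]
Letting $\vep\downarrow0$ proves the lower bounds.

It remains to bound $L_1$ and $L_3$ from above. Fix a small $\vep>0$, and take $J$ from Proposition~\ref{prp:grad}. Since $|J-\Jc|\le1/\bD(N)$, it suffices by monotonicity to estimate $m^*(J)$ and $\xi(J)$. Summing \eqref{grad}, we have for large $N$
\begin{align}\label{tail}
g(n)-g(N^5)\le N^{2-2\rho+3\vep}n^{-2}\qquad[N\le n\le N^5].
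\end{align}

\Step{Step 2: The ordered side.}
Let $J\ge\Jc$ and $n=\lceil N^{1+8\vep}\rceil$. The right side of \eqref{tail} is at most $N^{-2\rho-13\vep}$, whereas $g(n)\ge g_\rc(n)\gtrsim N^{-2\rho-12\vep}$ by \eqref{range}. By (e),
\[
m^*(J)^2\ge g(N^5)-CN^{-5}\gtrsim N^{-2\rho-12\vep}.
\]
Letting $\vep\downarrow0$ proves the upper bound on $L_1$.

\Step{Step 3: The disordered side.}
Let $J\le\Jc$, $A=\partial\Lambda_j$ and $P(j)=\sum_{i=0}^j(i+1)g(i)$. By (d), $\sum_{y\in A}G(x-y)$ lies between $cP(j)$ and $CP(j)$ for every $x\in A$. For a probability vector $\varphi$ on $A$, the Schwarz inequality gives
\[
(\varphi,G\varphi)\ge\frac{(\varphi,G\mathbf 1_A)^2}{(\mathbf 1_A,G\mathbf 1_A)}\ge\frac{cP(j)}{j^2}.
\]
The infinite-volume limit of \eqref{cap} therefore yields
\[
g(j+k)\le\frac{Cj^2g(j)}{P(j)}\,g(k)\qquad[j,k\ge1].
\]
If the prefactor is at most $1/2$, then $\xi\le2j$. So there is an absolute constant $c_0>0$ such that $j^2g(j)\ge c_0P(j)$ whenever $2j<\xi$. For such $j$, we have $P(j-1)\le(1-c_0/j)P(j)$.

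Let $n=\lceil N^{1+4\vep/c_0}\rceil$, which is at most $N^2$ for small $\vep$, and suppose that $\xi(J)>2n$. By \eqref{stab}, $P(N)\gtrsim N^{2-2\rho}$. Hence
\[
n^2g(n)\ge c_0P(n)\ge cP(N)(n/N)^{c_0}\gtrsim N^{2-2\rho+4\vep}.
\]
For large $N$ this contradicts \eqref{tail}, because $g(N^5)\le g_\rc(N^5)\lesssim N^{-5}$. Thus $\xi(J)\le2n$. Letting $\vep\downarrow0$ completes the proof.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y=\limsup_{r\uparrow\infty}\log\bD(r)/\log r$, so that $\kappa\le y\le3$.

\Step{Step 1: Existence of good scales.}
We claim that, if $\bD(r)=r^{y+o(1)}$ along a sequence, then there is a good sequence $N=r^{1+o(1)}$ with $D(N)=N^{y+o(1)}$.

Suppose first that $y>\kappa$. Let $N\le r$ attain the maximum in the definition of $\bD(r)$. Then $D(N)=\bD(N)$, and
\[
r^{y+o(1)}=D(N)(r/N)^\kappa\le r^{\kappa+o(1)}N^{y-\kappa}.
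\]
This forces $N=r^{1-o(1)}$, and the claim follows.

Suppose next that $y=\kappa$. Then $\bD(r)=r^{\kappa+o(1)}$ for all $r$. By (f) and Proposition~\ref{prp:len},
\[
c\sqrt t\le m^*(\Jc+t)\le t^{\rho/\kappa+o(1)}.
\]
So $\kappa\ge2\rho$, which together with \eqref{range} gives $\rho=1/2$ and $\kappa=1$. Work at $\Jc$, and write $u=o$, $v=(0,0,1)$, $x=(0,0,-n)$ and $z=(0,0,n+1)$. By \eqref{switch} and \eqref{three},
\[
g(n)^2-g(n+1)^2=\W^{uvxz}[x\cn u]-\W^{uvxz}[x\cn v]\le\cE(x,z)\le\Omega(n/2)\pi(n/2)^2.
\]
The first inequality holds because $x\cn u$ and $x\ncn v$ force $x\ncn z$. By convexity and \eqref{eta}, $\psi(n)\ge n^{-2-o(1)}$. Hence $\Omega(n)\ge n^{-2-o(1)}$, and Lemma~\ref{lmm:mix}(ii) with Proposition~\ref{prp:theta} gives $D(n)\ge n^{1-o(1)}$. Every sequence is therefore good, and the claim holds with $N=r$.

\Step{Step 2: The scaling laws.}
By the definition of $y$, we have $L(t)\ge t^{-1/y+o(1)}$. Step 1 and Proposition~\ref{prp:len} then give
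\[
\liminf_{t\downarrow0}\frac{\log L_i(t)}{\log(1/t)}=\frac1y\quad[i=1,2,3],\qquad
\limsup_{r\uparrow\infty}\frac{\log D(r)}{\log r}=y.
\]
That is, $\beta/\rho=\gamma/(3-2\rho)=\nu=1/y$ and $\iota=3-y$. This proves \eqref{main}.

\Step{Step 3: Existence of the limits.}
If one of $\beta,\gamma,\nu$ is a limit, then Proposition~\ref{prp:len} gives $L(t)\le t^{-1/y+o(1)}$. Taking $t=1/\bD(r)$, we get $\bD(r)=r^{y+o(1)}$ for all $r$. The same is clear if $\iota$ is a limit. In either case, Step 1 and the monotonicity of $E_\rc$ give $D(r)=r^{y+o(1)}$ for all $r$, so every sequence is good. Since $1/\bD(L(t))\le t$, Proposition~\ref{prp:len} yields $L_i(t)=t^{-1/y+o(1)}$ for $i=1,2,3$. Thus all four lower limits are limits.

\Step{Step 4: The specific heat.}
Assume that we are in the situation of Step 3. Let $J=\Jc-t$, $L=L(t)$ and $N=\lfloor L^{1-\vep}\rfloor$. For a bond $b$ at distance $\ell$ from $o$, the Markov property gives $\Exp{\sigma_e;\sigma_b}\le\Omega(\ell/4)^2$, and the Gaussian inequality gives $\Exp{\sigma_e;\sigma_b}\le Ce^{-\ell/\xi}$. Use the first bound, with \eqref{stab} and the monotonicity of $\Omega$, for $\ell\le L^{1+\vep}$. Use the second for larger $\ell$. This gives
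\[
c_v\le L^{C\vep}\max\{1,L^{2y-3}\}.
\]

For the lower bound, let $\Phi=\sum_{x\in\Lambda_{2N}}\sigma_x$ and $U=\sum_{x\in\Lambda_N}\sigma_{e+x}$. By (a), $\Exp{U;U}\le|\Lambda_N|c_v$ and $\Exp{\Phi^4}\le3\Exp{\Phi^2}^2\lesssim N^{12-4\rho}$. Proposition~\ref{prp:resp} and the Schwarz inequality give
\[
\bD(N)N^{6-2\rho}\lesssim\Exp{U;\Phi^2}\lesssim(N^3c_v)^{1/2}N^{6-2\rho}.
\]
Hence $c_v\gtrsim N^{2y-3}$. Also $c_v\ge\Exp{\sigma_e;\sigma_e}\ge c$. Letting $\vep\downarrow0$ and using $L=t^{-\nu+o(1)}$ and $y=1/\nu$, we obtain \eqref{alpha}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{a82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} \textbf{86} (1982).
\bibitem{abf} M.~Aizenman, D.J.~Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} \textbf{47} (1987).
\bibitem{ad} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. \emph{Ann. of Math.} \textbf{194} (2021).
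\bibitem{af} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} \textbf{44} (1986).
\bibitem{dss} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} \textbf{186} (2023).
\bibitem{dm} H.~Duminil-Copin and I.~Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} \textbf{10} (2022).
\bibitem{dp} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} \textbf{406} (2025).
\bibitem{egps} D.~van Engelenburg, C.~Garban, R.~Panis and F.~Severo. One-arm exponents of the high-dimensional Ising model. arXiv:2510.23423.
\bibitem{f69} M.E.~Fisher. Rigorous inequalities for critical-point correlation exponents. \emph{Phys. Rev.} \textbf{180} (1969).
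\bibitem{fss} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} \textbf{50} (1976).
\bibitem{g70} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} \textbf{16} (1970).
\bibitem{ghs} R.B.~Griffiths, C.A.~Hurst and S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} \textbf{11} (1970).
\bibitem{hhs} S.~Handa, M.~Heydenreich and A.~Sakai. Mean-field bound on the 1-arm exponent for Ising ferromagnets in high dimensions. arXiv:1612.08809.
\bibitem{h77} G.C.~Hegerfeldt. Correlation inequalities for Ising ferromagnets with symmetries. \emph{Comm. Math. Phys.} \textbf{57} (1977).
\bibitem{k87} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} \textbf{109} (1987).
\bibitem{l77} J.L.~Lebowitz. Coexistence of phases in Ising ferromagnets. \emph{J. Stat. Phys.} \textbf{16} (1977).
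\bibitem{lmx} X.~Li, W.~Mei and A.~Xia. Scaling relations for the three-dimensional Ising model. arXiv:2612.27027.
\bibitem{mms} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} \textbf{17} (1977).
\bibitem{n75} C.M.~Newman. Gaussian correlation inequalities for ferromagnets. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{33} (1975).
\bibitem{p26} Y.R.~Pei. Polynomial one-arm decay for the critical Ising model in dimension three. arXiv:2612.12311.
\bibitem{s81} A.D.~Sokal. More inequalities for critical exponents. \emph{J. Stat. Phys.} \textbf{25} (1981).
\end{thebibliography}

\end{document}
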